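\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\sL{{\mathsf L}}
\newcommand\sR{{\mathsf R}}
\newcommand\cB{{\mathcal B}}
\newcommand\cT{{\mathcal T}}
\newcommand\cX{{\mathcal X}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Wild attractors for asymmetric unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unimodal maps whose turning point has order $\alpha$ on the left and order $\beta$ on the right, with $1<\alpha<\beta$. Kozlovski and van Strien conjectured that such maps never have wild attractors. We disprove this for every such pair of orders: there is a piecewise power map, topologically exact on its core, for which Lebesgue almost every orbit accumulates exactly on a Cantor set. The map comes from a fixed point of a Thurston map acting on configurations with prescribed combinatorics. In contrast with the symmetric case, the orders can be arbitrarily close to $1$ and the attractor is not minimal.
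\end{abstract}

\maketitle

\section{Introduction}

In 1985 Milnor \cite{Milnor} asked whether an interval map can have one attractor in the sense of Baire category and another in the sense of Lebesgue measure. Consider a unimodal map with negative Schwarzian derivative and non-flat turning point $c$, which is transitive on an interval. A generic orbit is dense in that interval. According to Blokh and Lyubich \cite{BL}, either almost every orbit is dense too, or almost every orbit accumulates exactly on a Cantor set, namely $\omega(c)$. In the second case $\omega(c)$ is called a \emph{wild attractor}. This does not happen when $c$ is quadratic, by a theorem of Lyubich \cite{Lyubich}, nor when its order is at most $2$, see \cite{GSS}, \cite{Shen}. It does happen for Fibonacci maps of large order, as was discovered by Bruin, Keller, Nowicki and van Strien \cite{BKNS}, see also \cite{Bruin}.

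In all these results the turning point has the same order on its two sides. Kozlovski and van Strien \cite{KvS} began the study of \emph{strongly asymmetric} maps, for which the left order $\alpha$ is smaller than the right order $\beta$. For period doubling with $\alpha=1$ they found super-exponential scaling. Expecting similar scaling in general, they stated among their open questions the belief that wild attractors do not exist when $1<\alpha<\beta$, however large the orders are. Since then Olivares-Vinales and Shen \cite{OS} have proved that asymmetric unimodal maps have no wandering intervals, so that their topological theory is the usual one. To our knowledge the question on attractors has remained open. Our main result, Theorem~\ref{TheoremMain}, shows that wild attractors exist for every pair $1<\alpha<\beta$.

We find the maps with the method used by Marchese and Palmisano \cite{MP} to realize Rauzy paths in full families of generalized interval exchanges, which goes back to Thurston (see \cite[Chapter II]{dMvS} for interval maps). One fixes the combinatorics first, extends the pull-back of configurations to degenerate ones, applies Brouwer's theorem, and shows that the fixed point is not degenerate. In \cite{MP} the last step follows from a cyclic permutation of the boundary faces. Here it follows from an induction which also determines the geometry of the critical orbit. Proving wildness through a drift towards the turning point is the idea of \cite{BKNS}, although there the geometry is bounded and here it degenerates. Our bookkeeping of logarithmic sizes is similar in spirit to Benedetto's construction of $p$-adic wandering domains \cite{Benedetto}.

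Informally, the mechanism is the following. In the coordinate $h=-\log|f(x)-f(0)|$, each close return of the turning point $0$ defines a band of values of $h$ on which an iterate of $f$ is almost affine with slope $\beta$. We let $0$ come back on the left, where the order is only $\alpha$. This allows the bands to grow geometrically, with ratio close to $\beta/\alpha$. Orbits travel from band to band and are lost only near the ends of the bands, in windows whose size grows polynomially. The losses are therefore summable.

\subsection{Statement of results}

Fix real numbers $1<\alpha<\beta$. For $P>1$ and $K>0$ consider the map $f=f_{P,K}$ given by
$$
f(x):=P-\varphi(x),
\qquad
\varphi(x):=
\begin{cases}
K|x|^\alpha & \textrm{ if } x\leq0,\\
x^\beta & \textrm{ if } x\geq0.
\end{cases}
$$
It is $C^1$, and away from $0$ it is analytic with negative Schwarzian derivative. Set $p:=P^\beta-P$ and $I:=[-p,P]=[f^2(0),f(0)]$. If $f(-p)>-p$ then $f(I)=I$, and we call $I$ the \emph{core} of $f$. In this case the restriction of $f$ to the interval bounded by its negative fixed point and by the other preimage of that point belongs to the class $\mathcal A_{\alpha,\beta}$ of \cite{KvS}.

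\begin{definition}
The map $f$ is \emph{topologically exact} if every non-trivial subinterval of $I$ is mapped onto $I$ by some iterate. It has a \emph{wild attractor} if it is topologically exact, $\omega(0)$ is a Cantor set, and $\omega(x)=\omega(0)$ for Lebesgue almost every $x\in I$.
\end{definition}

An exact map is not renormalizable, and its generic orbit is dense in $I$. We refer to the statement below as the \emph{Wild Attractor Theorem}.

\begin{theorem}
\label{TheoremMain}
Let $1<\alpha<\beta$. For every $P>1$ close enough to $1$ there are uncountably many $K>0$ such that $f_{P,K}$ has a wild attractor. Moreover this attractor contains a repelling fixed point.
\end{theorem}

Apart from classical results in \cite{dMvS}, the proof uses the following case of the main theorem of \cite{OS}. Recall that an interval is \emph{wandering} if its iterates are pairwise disjoint and do not converge to a periodic orbit.

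\begin{theorem}[Olivares-Vinales, Shen]
\label{TheoremOS}
If $f_{P,K}(-p)>-p$, then $f_{P,K}:I\to I$ has no wandering interval.
\end{theorem}

\begin{remark}
Theorem~\ref{TheoremMain} covers the orders $(\alpha,\beta)=(2,3)$, and also all pairs with $\beta\leq2$, the range where symmetric maps have no wild attractors. Its last assertion is another difference from the symmetric case, where wild attractors are minimal sets \cite{Lyubich}, \cite{Martens}.
\end{remark}

\begin{remark}
Our combinatorics is not the Fibonacci one, and our values of $K$ are large, of the order of $p^{-\alpha}$. We make no claim about asymmetric Fibonacci maps, or about the case $\alpha=\beta$ with $K\neq1$.
\end{remark}

\subsection{Contents of this paper}

In \S~\ref{SectionEstimates} we collect estimates valid for all relevant values of $K$. In \S~\ref{SectionCombinatorics} we prescribe the scales of the close returns and a symbolic word meant to produce them.

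In \S~\ref{SectionProofMain} we deduce Theorem~\ref{TheoremMain} from Theorem~\ref{TheoremRealization}, which says that the word and the scales are realized by some $K$.

In \S~\ref{SectionThurston} we define the Thurston map, extend it to degenerate configurations and obtain a fixed point. In \S~\ref{SectionNonDegenerate} we show that this fixed point is a true orbit with the prescribed scales, which proves Theorem~\ref{TheoremRealization}.

\section{Estimates for the family}
\label{SectionEstimates}

Set $u:=-\log p$. A \emph{constant} is a positive number depending only on $\alpha$ and $\beta$, and the symbols $O(\cdot)$ and $\asymp$ refer to such constants. For positive quantities, $X=Yu^{O(1)}$ means that $u^{-C}\leq X/Y\leq u^C$ for a constant $C$. We always assume that $p$ is smaller than a suitable constant. We write $v:=f(-p)$, so that $K=(P-v)p^{-\alpha}$.

\subsection{The right branch}

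The branch $R(x):=P-x^\beta$ is a decreasing bijection from $[0,P]$ to $I$, and does not depend on $K$. Let $g:I\to[0,P]$ be its inverse, $\xi$ its fixed point and $\mu:=|DR(\xi)|$.

\begin{lemma}
\label{LemmaRightBranch}
We have $\mu>1$ and $\log\mu\asymp1$. There are a constant $\zeta<(1-\xi)/2$ and integers $4\leq\nu_0\leq\nu_1=O(\log u)$, with $\nu_0$ even, such that the following holds.
\begin{enumerate}
\item $g^{\nu_0}([-p,0])\subset[\xi/2,\xi-2\zeta]$.
\item For $y\in I$ we have $|g^n(y)-\xi|\leq\mu^{-n}u^{O(1)}$ for all $n\geq0$, and $|g^n(y)-\xi|\leq\zeta$ for $n\geq\nu_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the limit map $R_0(x)=1-x^\beta$ on $[0,1]$, with fixed point $\xi_0$. Concavity of the logarithm gives $\beta^\beta>(\beta+1)^{\beta-1}$, that is $R_0(x_0)<x_0$ for $x_0=\beta/(\beta+1)$. Hence $\xi_0<x_0$ and $|DR_0(\xi_0)|=\beta(1-\xi_0)/\xi_0>1$. The map $R_0^2$ has negative Schwarzian derivative on $(0,1)$. By the Minimum Principle its derivative equals $1$ at most twice, so its only fixed points are $0$, $\xi_0$ and $1$. Thus $R_0^{-n}\to\xi_0$ locally uniformly on $(0,1)$. For small $p$ the same convergence holds for $g$ on the invariant interval $Z:=[\xi/2,g(\xi/2)]$, uniformly in $p$. Linearization at $\xi$ gives
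\begin{equation}
\label{EquationKoenigs}
|g^n(y)-\xi|\asymp\mu^{-n}|y-\xi|
\quad\textrm{ and }\quad
|Dg^n(y)|\asymp\mu^{-n}
\quad\textrm{ for } y\in Z,\ n\geq0.
\end{equation}
Since $R^2(x)+p=P^\beta-(P-x^\beta)^\beta$, we also have
\begin{equation}
\label{EquationDoubleStep}
R^2(x)+p\asymp x^\beta\asymp x\,DR^2(x)
\quad\textrm{ for } 0<x\leq\xi.
\end{equation}
In particular $g^2(y)\asymp(y+p)^{1/\beta}$ on $[-p,\xi]$. So $g^2(-p)=0$, then $-\log g^4(-p)=u/\beta+O(1)$, and each further application of $g^2$ divides $-\log y$ by $\beta$, up to a bounded error. After $O(\log u)$ applications the orbit exceeds a constant, and boundedly many more bring it beyond $\xi/2$.

Let $\nu_0$ be the first even integer with $g^{\nu_0}(-p)\geq\xi/2$. Then $g^{\nu_0}(0)=g^{\nu_0+2}(-p)<g^4(\xi/2)$, which gives Point (1). Every $y\in I$ enters $Z$ within $\nu_0+1$ steps, so Point (2) follows from Equation~\eqref{EquationKoenigs}.
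\end{proof}

Fix a constant $\eps_0\leq1/2$ such that, for $|y-\xi|\leq\zeta$ and $v\in[\xi/2,\xi-2\zeta]$, the negative preimage of $y$ under $f$ satisfies
\begin{equation}
\label{EquationMirror}
-p\Big(\frac{P-y}{P-v}\Big)^{1/\alpha}\in[-(1-\eps_0)p,-\eps_0p].
\end{equation}

\begin{lemma}
\label{LemmaRuns}
Let $y\in[-(1-\eps_0)p,\xi/4]$, $n\geq\nu_0$ and $x:=g^n(y)$. Then
$$
x-\xi=(-1)^{n+1}\mu^{-n}u^{O(1)},
\qquad
|DR^n(x)|=\mu^n(y+p)u^{O(1)},
\qquad
\sum_{j=0}^{n-1}\frac{|DR^j(x)|}{R^j(x)}\leq\mu^nu^{O(1)}.
$$
\end{lemma}

\begin{proof}
Write $y_i:=g^i(y)$, and let $i_0\leq\nu_0$ be the first even index with $y_{i_0}\geq\xi/2$. Then $y_{i_0}\leq g^2(\xi/2)$ and $\mu^{i_0}=u^{O(1)}$, so Equation~\eqref{EquationKoenigs} gives the first estimate.

For even $i\geq2$ we have $y_i\geq p$, hence $y_i+p\asymp y_i$. By Equation~\eqref{EquationDoubleStep}, the quantity
$$
Q_i:=(y+p)|Dg^i(y)|/y_i
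$$
satisfies $Q_2\asymp1$, and $Q_{i+2}\asymp Q_i$ for even $i$ with $2\leq i<i_0$. For odd $i<i_0$ we have $y_i\geq\xi$ and $|Dg(y_{i-1})|\asymp1$, so $Q_i\leq u^{O(1)}$. For $i\geq i_0$, Equation~\eqref{EquationKoenigs} gives $Q_i=\mu^{-i}u^{O(1)}$. The case $i=n$ is the second estimate. The third follows from $|DR^{n-i}(x)|/y_i=Q_i/(y_nQ_n)$ by summing over $1\leq i\leq n$.
\end{proof}

\subsection{Shadowing the critical orbit}

For $n\geq1$ set $c_n:=f^n(0)$ and, as long as these points are non-zero,
$$
B_n:=-Df^{n-1}(c_1),
\qquad
\rho_n:=\frac{|B_n|}{|c_n|},
\qquad
A_n:=\sum_{j=1}^{n-1}\rho_j.
$$
The next estimate is standard, compare \cite{Tsujii}. What matters is that it is uniform in $K$.

\begin{lemma}
\label{LemmaShadowing}
There is a constant $\eps_1$ with the following property. Let $v\in[0,\xi]$, $n\geq2$, and assume that $c_j\neq0$ for $1\leq j<n$.
\begin{enumerate}
\item If $x\in I\setminus\{0\}$ and $\eps:=\varphi(x)A_n\leq\eps_1$, then $f^j(x)=c_je^{O(\eps)}$ for $1\leq j<n$, and
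$$
f^n(x)-c_n=B_n\varphi(x)e^{O(\eps)},
\qquad
x\,Df^n(x)=\gamma B_n\varphi(x)e^{O(\eps)},
$$
where $\gamma=\alpha$ if $x<0$ and $\gamma=\beta$ if $x>0$. All the factors $e^{O(\eps)}$ lie in $[1/2,2]$. Moreover $\sum_{j=0}^{n-1}|Df^j(x)|/|f^j(x)|=O(1/|x|)$.
\item If $0<(y-c_n)/B_n\leq\eps_1/(2A_n)$, then on each side of $0$ there is a point $x$ as in Point (1) with $f^n(x)=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|z-c_i|\leq|c_i|/2$, then $|\log(Df(z)/Df(c_i))|\leq2\beta|z-c_i|/|c_i|$. Suppose that for every $i<j$ the interval $f^{i-1}([f(x),P])$ has length at most $2\varphi(x)|B_i|$, which is at most $2\eps|c_i|$. Then on $[f(x),P]$ we have $|\log(-Df^{j-1}/B_j)|\leq4\beta\eps$. For small $\eps_1$ this gives the same length bound for $i=j$, so by induction both bounds hold for all $j\leq n$. Point (1) follows because $x\,Df(x)=-\gamma\varphi(x)$.

On each side of $0$ in $I$ the function $\varphi$ takes all values in $(0,P-\xi]$, and $A_n\geq1/P$. So Point (2) follows from Point (1) and the intermediate value theorem.
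\end{proof}

\section{Prescribed scales and prescribed combinatorics}
\label{SectionCombinatorics}

\subsection{Returns and bands}

The \emph{height} of $x\neq0$ is $h(x):=-\log\varphi(x)$. Explicitly,
\begin{equation}
\label{EquationHeight}
h(x)=-\beta\log x\ \textrm{ for } x>0,
\qquad
h(x)=\alpha(-\log|x|-u)-\log(P-v)\ \textrm{ for } x<0.
\end{equation}
Set $\theta:=(1-\beta^{-1/2})/4$, and fix $t\in(1,\beta/\alpha)$ so close to $\beta/\alpha$ that
\begin{equation}
\label{EquationChoiceT}
\Big(1-\frac{\alpha t}{\beta}\Big)\frac{t}{t-1}\leq\theta.
\end{equation}
This choice is where we use $\alpha<\beta$. Let $m$ be a large integer, fixed in Lemma~\ref{LemmaMargins} below, and let $q:=\lceil\beta^{m+1}/t\rceil+2$. For $k\geq0$ set
$$
s_k:=t^ku,
\qquad
Y_k:=s_0+\dots+s_k,
\qquad
\eta_k:=\beta^{-m-1/2}s_k,
\qquad
\delta_k:=\theta\beta^{-m}s_k,
$$
and for $k\geq1$ set
$$
o_k:=\beta Y_{k-1}-\beta\eta_k,
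\qquad
J_k:=[\beta Y_{k-1},\beta Y_{k-1}+\beta\delta_{k-1}].
$$

We now list a sequence of \emph{returns}. Each has a \emph{level}, a \emph{band} and a \emph{depth}. For the moment these are only numerical data.
\begin{itemize}
\item Level $0$ consists of one \emph{principal} return, with band $[0,u]$ and depth $u$.
\item Level $k\geq1$ starts with one \emph{principal} return, with band $o_k+[\eta_k,\eta_k+s_k]$ and depth $Y_k$. It continues with $q$ \emph{folding} returns, all with depth $Y_k+\delta_k$. The $i$-th of them has band $o_k+\beta^{1/2}s_k+[(i-2)\delta_k,(i-1)\delta_k]$.
\end{itemize}
Number the returns in this order by $r=0,1,2,\dots$. Denote by $k(r)$, $[a_r,b_r]$ and $y_r$ the level, band and depth of $r$, and by $r_k$ the principal return of level $k$. By construction
\begin{equation}
\label{EquationBandLength}
b_r-a_r=y_r-Y_{k(r-1)}
\quad\textrm{ for } r\geq1.
\end{equation}
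The \emph{model map} of $r$ is $M_r(h):=\beta(h-b_r+y_r)$. For $k\geq1$ the map $M_{r_k}$ is the dilation by $\beta$ centered at $o_k$, and the model map of each folding return of level $k$ sends its band onto $J_{k+1}$. Finally set $\lambda_r:=\alpha(y_r-u)$. Up to a bounded error, this is the height of the negative point $-e^{-y_r}$.

\begin{lemma}
\label{LemmaMargins}
One can fix $m$ and a constant $\eps_2$ such that $q<\beta^{m+1}$, $\eta_1\leq u/2$, $a_r\geq b_{r-1}$ for all $r\geq1$, and the following holds for all $k\geq1$.
\begin{enumerate}
\item $\beta^{-1/8}s_k\leq s_k+\eta_k-\eta_{k+1}\leq s_k+\eta_k\leq\beta^{1/8}s_k$.
\item $b_{r_k-1}+\eps_2s_k\leq\lambda_r\leq a_{r_k}-\eps_2s_k$ for every return $r$ of level $k$.
\item For $0\leq i<m$ the interval $M_{r_k}^i(J_k)$ lies in the band of $r_k$, and $M_{r_k}^m(J_k)$ lies in the union of the folding bands of level $k$. In both cases the distance from the endpoints of that interval is at least $\eps_2s_k$.
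\end{enumerate}
\end{lemma}

\begin{proof}
The ratios $\eta_k/s_k$ and $\delta_k/s_k$ do not depend on $k$ or $u$, and tend to $0$ as $m\to\infty$. For large $m$ this gives Point (1), $\eta_1\leq u/2$ and $a_{r_k+1}>b_{r_k}$. Also $q<\beta^{m+1}$ for large $m$, because $t>1$. The inequality $a_{r_k}>b_{r_k-1}$ is contained in Point (2).

Since $Y_k-u=tY_{k-1}$, the number $\lambda_r$ equals $\alpha tY_{k-1}$ or $\alpha tY_{k-1}+\alpha\delta_k$. We have $a_{r_k}=\beta Y_{k-1}-(\beta-1)\eta_k$ and $\alpha t<\beta$, so the upper bound in Point (2) holds for large $m$. For the lower bound, $Y_{k-1}\leq s_{k-1}t/(t-1)$ and Equation~\eqref{EquationChoiceT} give $\lambda_r\geq\beta Y_{k-1}-\theta\beta s_{k-1}$. It remains to see that $b_{r_k-1}\leq\beta Y_{k-1}-3\theta\beta s_{k-1}$. Recall that $\beta-\beta^{1/2}=4\theta\beta$. For $k=1$ the inequality follows from $b_0=u$. For $k\geq2$ it follows from
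$$
\beta Y_{k-1}-o_{k-1}\geq\beta s_{k-1},
\qquad
b_{r_k-1}-o_{k-1}\leq\beta^{1/2}s_{k-1}+q\delta_{k-1}\leq(\beta^{1/2}+\theta\beta)s_{k-1}.
$$

Finally $M_{r_k}^i(J_k)=o_k+\beta^{i+1}[\eta_k,\eta_k+\delta_{k-1}]$. For $i<m$ this is contained in $o_k+[\beta\eta_k,(1-3\theta)s_k]$. For $i=m$ it equals $o_k+\beta^{1/2}s_k+[0,\beta^{m+1}\delta_k/t]$, and $\beta^{m+1}/t\leq q-2$. Point (3) follows.
\end{proof}

\subsection{Words}

Negative points have \emph{symbol} $\sL$ and positive points have symbol $\sR$. We define a word $w=w_1w_2\dots$ in these symbols, intended as the itinerary of $c_1,c_2,\dots$. The return $r$ will take place at a time $T_r$.

Set $w_1:=\sR$ and $T_0:=2$. For $r\geq1$, the letters in positions $T_{r-1},\dots,T_r-1$ form the word
\begin{equation}
\label{EquationWord}
E_{r-1}\;\sL\;\sR^{N_r}\;W_1^{m+1}W_2^{m+1}\cdots W_{k(r-1)}^{m+1}.
\end{equation}
This also defines $T_r$. The product of the $W_j$ is empty when $r=1$. We denote by $\tau_r$ the position of the first letter of the block $\sR^{N_r}$. The ingredients are the following.
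\begin{itemize}
\item $W_j:=\sR\,w_1\cdots w_{T_{r_j}-1}$ for $j\geq1$.
\item $E_0:=\sL\,\sR^{\nu_0}$, and $E_r:=\sL\,w_1\cdots w_{\tau_{r_k}-1}\,\sR^{n_r}$ for a return $r$ of level $k\geq1$.
\item $n_r$ is an integer with $|n_r-(\lambda_r-b_{r_k-1})/\log\mu|\leq1$, which has the same parity as the number of letters $\sR$ in $w_1\cdots w_{\tau_{r_k}-1}$.
\item $N_r$ is an integer with $\nu_1\leq N_r-(a_r-b_{r-1})/\log\mu\leq\nu_1+4$, whose parity makes the number of letters $\sR$ in $w_1\cdots w_{T_r-1}$ odd.
\end{itemize}
Each step uses only letters which are already defined. By Lemma~\ref{LemmaMargins} we have $n_r\geq\nu_1$. There are at least two choices for each $N_r$, so we obtain uncountably many words, which we call \emph{planned words}.

The branch with symbol $\sR$ is decreasing and the other one is increasing. So the parity conditions mean that, if the critical orbit follows $w$, then
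\begin{equation}
\label{EquationSigns}
B_{T_r}>0
\quad\textrm{ and }\quad
(-1)^{n_r+1}B_{\tau_{r_k}}>0
\quad\textrm{ for } k=k(r)\geq1.
\end{equation}

\begin{lemma}
\label{LemmaForbidden}
A planned word does not contain $\sL\sR\sR\sR\sL$.
\end{lemma}

\begin{proof}
By induction, each word \eqref{EquationWord}, and hence each $W_j$, ends with at least four letters $\sR$. Consider a maximal block of letters $\sR$ in \eqref{EquationWord}. There are three possibilities. It may be the single letter $w_1$ in $E_{r-1}$. It may contain the final block of $E_{r-1}$, the block $\sR^{N_r}$ or the final block of some $W_j$, and then its length is at least four. Otherwise it is a copy of an earlier block of $w$ lying between two letters $\sL$. So, by induction, no such block has length three.
\end{proof}

\section{Proof of the Wild Attractor Theorem}
\label{SectionProofMain}

We derive Theorem~\ref{TheoremMain} from the following statement, whose proof occupies \S~\ref{SectionThurston} and \S~\ref{SectionNonDegenerate}.

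\begin{theorem}
\label{TheoremRealization}
There is a constant $C_*\geq1$ such that the following holds for small $p$, with $e_k:=C_*(k+1)^2\log u$. For any planned word $w$ there is $K>0$ such that $v\in[\xi/2,\xi)$ and $c_n$ is non-zero with symbol $w_n$ for all $n\geq1$. Moreover, for every return $r\geq1$ of level $k$,
$$
\big|-\log|c_{T_r}|-y_r\big|\leq e_k,
\qquad
|\log\rho_{T_r}-b_r|\leq e_k,
\qquad
\log A_{T_r}\leq a_r+e_k,
\qquad
A_{\tau_r}\leq u^{C_*}|B_{\tau_r}|.
$$
\end{theorem}

Fix such a map $f$ for the rest of this section. Observe that $e_k/s_k=O(u^{-1}\log u)$, uniformly in $k$. Since $c_{T_r}\to0$, the set $\omega(0)$ is the closure of the critical orbit, and this orbit is infinite. Since $N_{r_k}\to\infty$, Lemma~\ref{LemmaRightBranch} gives $c_{\tau_{r_k}}\to\xi$. So $\omega(0)$ contains the repelling fixed point $\xi$.

\subsection{Preliminary Lemmas}

\begin{lemma}
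\label{LemmaBandMaps}
Let $r\geq1$ have level $k$, and let $x>0$ have height $h\in[a_r+2e_k,b_r-2e_k]$. Then $f^j(x)=c_j\exp(O(e^{-e_k}))$ for $1\leq j<T_r$, and $f^{T_r}(x)>0$. The height $\Psi_r(h)$ of $f^{T_r}(x)$ satisfies
$$
|\Psi_r(h)-M_r(h)|\leq3\beta e_k
\quad\textrm{ and }\quad
D\Psi_r(h)=\beta\exp(O(e^{-e_k})).
$$
\end{lemma}

\begin{proof}
Write $T=T_r$. We have $\varphi(x)A_T\leq e^{-e_k}$ and $|c_T|\leq e^{-e_k}B_T\varphi(x)$. Lemma~\ref{LemmaShadowing} gives the first assertion, and
$$
f^T(x)=B_T\varphi(x)\exp(O(e^{-e_k})),
\qquad
x\,Df^T(x)=\beta B_T\varphi(x)\exp(O(e^{-e_k})).
$$
The first formula and $|\log B_T-(b_r-y_r)|\leq2e_k$ give the bound on $\Psi_r$. The quotient of the two formulas gives $D\Psi_r(h)=x\,Df^T(x)/f^T(x)$.
\end{proof}

\begin{lemma}
\label{LemmaPositiveMeasure}
The set $\cB:=\{x\in I:\omega(x)=\omega(0)\}$ has positive Lebesgue measure.
\end{lemma}

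\begin{proof}
By Point (3) of Lemma~\ref{LemmaMargins} and Lemma~\ref{LemmaBandMaps}, the iterate $\Psi_{r_k}^m$ is defined on $J_k$ and differs from $M_{r_k}^m$ by $O(e_k)$. So it maps $J_k$ into the union of the folding bands of level $k$.

Call $h\in J_k$ \emph{lost} if $\Psi_{r_k}^m(h)$ is within $4e_k$ of an endpoint of a folding band. Since $\Psi_{r_k}^m$ is increasing and expanding, the lost points have measure at most $8(q+1)e_k$. If $h$ is not lost, let $r$ be the folding return whose band contains $\Psi_{r_k}^m(h)$, and set $F_k(h):=\Psi_r\circ\Psi_{r_k}^m(h)$. Since $M_r$ maps that band onto $J_{k+1}$, Lemma~\ref{LemmaBandMaps} shows that $F_k(h)\in J_{k+1}$.

The map $F_k$ has at most $q$ increasing branches. Fix a constant $\Lambda$ with $q<\Lambda<\beta^{m+1}$. For small $p$ all the branches have derivative at least $\Lambda$, so $|F_k^{-1}(S)|\leq(q/\Lambda)|S|$ for every measurable $S\subset J_{k+1}$. Therefore the set of $h\in J_1$ whose successive images under $F_1,F_2,\dots$ include a lost point has measure at most
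$$
\sum_{k\geq1}(q/\Lambda)^{k-1}\,8(q+1)e_k=O(\log u).
$$
On the other hand $|J_1|\asymp u$. So the heights which are never lost form a set of positive measure, and so do the corresponding points $x>0$.

The orbit of such an $x$ is a concatenation of blocks, each starting at a point as in Lemma~\ref{LemmaBandMaps}, with levels tending to infinity. The starting points tend to $0$. The other points of a block follow $c_1,\dots,c_{T_r-1}$ with an error tending to $0$, and $T_r\to\infty$. Hence $\omega(x)$ is the closure of the critical orbit.
\end{proof}

\begin{lemma}
\label{LemmaExact}
All periodic orbits of $f$ are hyperbolic repelling, and $f$ is topologically exact.
\end{lemma}

\begin{proof}
Singer's theorem \cite[\S~II.6]{dMvS} uses the Schwarzian derivative only away from $0$. It says that a periodic orbit which is not hyperbolic repelling attracts $0$ or an endpoint of $I$. This is impossible, because these three points have the same infinite $\omega$-limit set.

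An interval on which all iterates are monotone is either wandering or asymptotic to periodic orbits \cite[\S~II.3]{dMvS}. By Theorem~\ref{TheoremOS} and the previous paragraph there is no such interval. So any interval $J$ has an iterate containing a neighborhood of $0$.

Let $\tau=\tau_{r_k}$ with $k$ large. We have $A_\tau\geq\rho_{T_{r_k-1}}\to\infty$. By Point (2) of Lemma~\ref{LemmaShadowing}, the image of that neighborhood under $f^\tau$ contains an interval with endpoint $c_\tau$ and length $\eps_1|B_\tau|/(2A_\tau)\geq\eps_1u^{-C_*}/2$. Now $c_\tau\to\xi$, and the intervals $g^n([-p,0])$ accumulate on $\xi$ from both sides. So for large $k$ this image contains one of them, and some iterate of $J$ contains $[-p,0]$.

The next iterate contains $[v,P]$. For $z\in[0,\xi]$ we have $f^2([z,P])\supset[R^2(z),P]$. Since $R^{\nu_0}(v)=c_{3+\nu_0}<0$, a further iterate contains $[0,P]$, and $f([0,P])=I$.
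\end{proof}

\subsection{Proof of Theorem~\ref{TheoremMain}}

The points $x\in(-p,0)$ with $f(x)\in g^3((-p,0))$ form a non-empty open interval, and their itinerary starts with $\sL\sR\sR\sR\sL$. By Lemma~\ref{LemmaForbidden} the set $\omega(0)$ misses this interval. Being forward invariant, it has empty interior by exactness. It has no isolated points, because it is the closure of an infinite recurrent orbit. So it is a Cantor set.

The set $\cB$ is completely invariant and $f$ is Lipschitz. By Lemmas~\ref{LemmaPositiveMeasure} and \ref{LemmaExact}, it meets every subinterval of $I$ in positive measure.

Suppose that $\omega(x)\not\subset\omega(0)$. Then the orbit of $x$ visits infinitely often an interval $V$ whose concentric double lies in $I\setminus\omega(0)$. The image under $f^n$ of a maximal interval of monotonicity has its endpoints in $\omega(0)$. So, at each visit time $n$, the double of $V$ pulls back diffeomorphically along the orbit of $x$. By the Koebe principle \cite[\S~IV.1]{dMvS}, the distortion of $f^n$ on the pull-back $V_n\ni x$ of $V$ is bounded independently of $n$. By exactness $|V_n|\to0$. Thus $\cB$ fills a definite proportion of arbitrarily small intervals containing $x$, and $x$ is not a density point of $I\setminus\cB$. It follows that $\omega(x)\subset\omega(0)$ for almost every $x$.

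Since all periodic orbits are hyperbolic repelling, Ma\~n\'e's theorem \cite[Chapter III]{dMvS} shows that the points whose orbit avoids a given neighborhood of $0$ form a null set. This theorem only involves $f$ outside that neighborhood, where $f$ is smooth. So for almost every $x$ we have $0\in\omega(x)$, and hence $\omega(x)=\omega(0)$.

Thus $f$ has a wild attractor, and we saw that it contains $\xi$. Different planned words give different values of $K$, which completes the proof. \qed

\section{The Thurston map}
\label{SectionThurston}

From now on we fix a planned word $w$.

\subsection{Configurations}

\begin{definition}
A \emph{configuration} is a sequence $\mathbf x=(x_n)_{n\geq1}$ with $x_n\in[-p,0]$ if $w_n=\sL$ and $x_n\in[0,P]$ if $w_n=\sR$. We denote by $\cX$ the space of configurations, which is compact in the product topology.
\end{definition}

A configuration selects a map of the family, namely the map $f_{\mathbf x}$ whose value at $-p$ is $v(\mathbf x):=\min\{x_3,\xi\}$. We say that $\mathbf x$ is \emph{degenerate} if $x_n=0$ for some $n$, or if $x_{n+1}<v(\mathbf x)$ for some $n$ with $w_n=\sL$. In the latter case $x_{n+1}$ has no preimage in $[-p,0]$.

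\subsection{Definition of the Thurston map}

For non-degenerate $\mathbf x$, the Thurston map replaces each $x_n$ by the preimage of $x_{n+1}$ under $f_{\mathbf x}$ on the side prescribed by $w_n$. We extend it to a map $\cT:\cX\to\cX$ by sending missing preimages to the boundary:
$$
\cT(\mathbf x)_n:=
\begin{cases}
g(x_{n+1}) & \textrm{ if } w_n=\sR,\\[1mm]
-p\,\min\Big\{1,\dfrac{P-x_{n+1}}{P-v(\mathbf x)}\Big\}^{1/\alpha} & \textrm{ if } w_n=\sL.
\end{cases}
$$

\begin{proposition}
The map $\cT$ has a fixed point in $\cX$.
\end{proposition}

\begin{proof}
Each coordinate of $\cT$ is a continuous function of two coordinates of $\mathbf x$. Fix $N$ and set $x_n=0$ for $n>N$. Brouwer's theorem, applied to the first $N$ coordinates, gives a configuration with $\cT(\mathbf x)_n=x_n$ for $n\leq N$. Any limit point of these configurations as $N\to\infty$ is fixed by $\cT$.
\end{proof}

\subsection{First properties of fixed points}

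Let $\mathbf x$ be a fixed point and set $f:=f_{\mathbf x}$. At this stage $\mathbf x$ might be degenerate.

\begin{lemma}
\label{LemmaFixedPoint}
The following holds.
\begin{enumerate}
\item We have $x_1=P$, $x_2=-p$ and $x_3=v\in[\xi/2,\xi-2\zeta]$.
\item For $r\geq1$ we have $|x_{\tau_r}-\xi|\leq\mu^{-N_r}u^{O(1)}$. The point $x_{\tau_r-1}$ lies in $[-(1-\eps_0)p,-\eps_0p]$, and $f(x_{\tau_r-1})=x_{\tau_r}$.
\item Let $z\in I$. Assume that $z,f(z),\dots,f^{j-1}(z)$ have symbols $w_n,\dots,w_{n+j-1}$ and that $f^j(z)=x_{n+j}$. Then $f^i(z)=x_{n+i}$ for $0\leq i\leq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The word $w$ starts with $\sR\sL\sR^{\nu_0}\sL$, so $x_3\in g^{\nu_0}([-p,0])$. Point (1) follows from Lemma~\ref{LemmaRightBranch} and the formula for $\cT$. We have $x_{\tau_r}\in g^{N_r}(I)$ with $N_r\geq\nu_1$, so Point (2) follows from Lemma~\ref{LemmaRightBranch} and Equation~\eqref{EquationMirror}. Point (3) holds by backward induction, since the formula for $\cT$ inverts $f$ whenever a preimage with the prescribed symbol exists in $I$.
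\end{proof}

\section{Non-degeneracy of fixed points}
\label{SectionNonDegenerate}

We keep the fixed point $\mathbf x$ and the map $f$. We say that $\mathbf x$ is \emph{regular up to $n$} if $x_j=c_j\neq0$ for all $j\leq n$. If $\mathbf x$ is regular up to $T_r$, we define the errors
$$
\Delta y_r:=-\log|c_{T_r}|-y_r,
\qquad
\Delta b_r:=\log\rho_{T_r}-b_r.
$$
Fix a constant $\eps_3$ which is small compared with $\beta-1$ and with the ratios $\eta_k/s_k$ and $\delta_k/s_k$. Each requirement on it below has the form $C\eps_3s_k<C's_k$, with constants $C,C'$ not depending on $\eps_3$. A return $r$ of level $k$ is \emph{accurate} if $\mathbf x$ is regular up to $T_r$ and
$$
|\Delta y_r|\leq\eps_3s_k,
\qquad
|\Delta b_r|\leq\eps_3s_k,
\qquad
\log A_{T_r}\leq a_r+\eps_3s_k.
$$
A return $r\geq1$ is \emph{prepared} if $\mathbf x$ is regular up to $\tau_r$ and
\begin{equation}
\label{EquationPrepared}
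u^{-C_1}\rho_{T_{r-1}}\leq|B_{\tau_r}|\leq u^{C_1}\rho_{T_{r-1}},
\qquad
A_{\tau_r}\leq u^{C_1}\rho_{T_{r-1}}.
\end{equation}
The constant $C_1$ is fixed in Lemma~\ref{LemmaDeparture}, and depends only on the constants of \S~\ref{SectionEstimates}. For $r\geq1$, our inductive hypothesis is
$$
(\mathrm H_r):\quad\textrm{the returns } 0,\dots,r-1 \textrm{ are accurate, and the returns } 1,\dots,r \textrm{ are prepared.}
$$
We will often use the chain rule $B_{n+j}=B_n\,Df^j(c_n)$. With Lemma~\ref{LemmaShadowing}, it shows that if Point (1) of that Lemma applies to $c_T$ for $n$ steps, then
\begin{equation}
\label{EquationBoundPeriod}
|B_{T+n}|\asymp\rho_T\,\varphi(c_T)|B_n|
\quad\textrm{ and }\quad
\rho_T+\dots+\rho_{T+n-1}=O(\rho_T).
\end{equation}

\subsection{The position of a return}

The point $x_{T_r}$ is determined by the letters which follow it, and these refer only to a part of the orbit already under control.

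\begin{lemma}
\label{LemmaPosition}
Assume $(\mathrm H_r)$. Set $k:=k(r)$, $\tau:=\tau_{r_k}$ and $z:=x_{T_r}$. Then $z<0$, $\varphi(z)A_\tau\leq\eps_1$ and $f^j(z)=x_{T_r+j}$ for $j\leq\tau$. Moreover
\begin{equation}
\label{EquationPositionOne}
\varphi(z)|B_\tau|=\mu^{-n_r}u^{O(1)},
\end{equation}
with an implied constant depending only on those of \S~\ref{SectionEstimates}, and
\begin{equation}
\label{EquationPositionTwo}
-\log|z|=y_r+\alpha^{-1}\Delta b_{r_k-1}+O(\log u).
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $E_r$, the point $y:=x_{T_r+\tau}$ equals $g^{n_r}(x_{\tau_{r+1}-1})$. Point (2) of Lemma~\ref{LemmaFixedPoint} and Lemma~\ref{LemmaRuns} give
$$
y-\xi=(-1)^{n_r+1}\mu^{-n_r}u^{O(1)},
\qquad
|c_\tau-\xi|\leq\mu^{-N_{r_k}}u^{O(1)}.
$$
By Point (2) of Lemma~\ref{LemmaMargins}, both $n_r\log\mu$ and $(N_{r_k}-n_r)\log\mu$ are at least $\eps_2s_k-O(1)$, which is much larger than $\log u$. In particular $|c_\tau-\xi|\leq|y-\xi|/2$. By Equation~\eqref{EquationSigns} the number $(y-c_\tau)/B_\tau$ is positive. Since $r_k$ is prepared, its product with $A_\tau$ is at most $\mu^{-n_r}u^{O(1)}\leq\eps_1/2$.

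Point (2) of Lemma~\ref{LemmaShadowing} now gives a negative point which follows the critical orbit and is sent to $y$ by $f^\tau$. By Point (3) of Lemma~\ref{LemmaFixedPoint} this point is $z$. This proves the first assertions and Equation~\eqref{EquationPositionOne}. Taking logarithms, and using Equation~\eqref{EquationPrepared} and the definition of $n_r$, we get
$$
h(z)=\log\rho_{T_{r_k-1}}+\lambda_r-b_{r_k-1}+O(\log u)=\lambda_r+\Delta b_{r_k-1}+O(\log u).
$$
Equation~\eqref{EquationPositionTwo} follows from Equation~\eqref{EquationHeight}.
\end{proof}

\subsection{Arrival at a return}

For a level $j$ whose principal return is accurate, set $p_j:=|c_{T_{r_j}}|$. In particular $p_0=p$. For $j\geq1$ set
$$
V_j:=o_j+[\beta^{1/4}\eta_j,\beta^{3/4}\eta_j].
$$
The next Lemma describes the pull-back along $W_j^{m+1}$.

\begin{lemma}
\label{LemmaDescent}
Let $j\geq1$, assume that $r_j$ is accurate and set $T:=T_{r_j}$. Let $z_0$ satisfy either
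\begin{itemize}
\item[(a)] $|z_0|\leq p_j/2$, or
\item[(b)] $z_0>0$ and $h(z_0)\in V_{j+1}$.
\end{itemize}
Then there are positive points $z_1,\dots,z_{m+1}$ such that $f^T(z_i)=z_{i-1}$ and $\varphi(z_i)A_T\leq\eps_1$ for each $i\geq1$, and $h(z_{m+1})\in V_j$. Moreover $z_i\,Df^T(z_i)\asymp z_{i-1}$, except for $i=1$ in case (a), where $z_1\,Df^T(z_1)\asymp p_j$.
\end{lemma}

\begin{proof}
Set $H:=\beta Y_j$ in case (a) and $H:=h(z_0)$ in case (b). Then $o_{j+1}\leq H\leq\beta Y_j$, so Point (1) of Lemma~\ref{LemmaMargins} gives $H-o_j\in[\beta^{7/8}s_j,\beta^{9/8}s_j]$. We construct the points inductively so that, for $i\geq1$,
\begin{equation}
\label{EquationDescent}
\big|h(z_i)-o_j-\beta^{-i}(H-o_j)\big|\leq\frac{3\beta}{\beta-1}\,\eps_3s_j.
\end{equation}
For $i=m+1$ this gives $h(z_{m+1})\in V_j$, because $\beta^{-m-1}(H-o_j)\in[\beta^{3/8}\eta_j,\beta^{5/8}\eta_j]$. For $1\leq i\leq m$ it gives $o_j+\beta^{5/4}\eta_j\leq h(z_i)\leq\beta(Y_j-\eps_3s_j)$, and hence
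$$
p_j\leq z_i\leq\exp\big(-Y_{j-1}-(\beta^{1/4}-1)\eta_j\big).
$$
The same two bounds hold for $z_0$ in case (b). In case (a) the upper bound holds for $p_j$, and $z_0+p_j\asymp p_j$.

Accuracy and Equation~\eqref{EquationBandLength} give $A_T/B_T\leq\exp(Y_{j-1}+3\eps_3s_j)$. So in all cases, once $z_i$ is constructed with $i\leq m$, we have $0<(z_i+p_j)/B_T\leq\eps_1/(2A_T)$. Since $c_T=-p_j$, Lemma~\ref{LemmaShadowing} provides $z_{i+1}>0$ with $f^T(z_{i+1})=z_i$, $\varphi(z_{i+1})A_T\leq\eps_1$ and
$$
B_T\,\varphi(z_{i+1})\asymp z_i+p_j\asymp z_{i+1}\,Df^T(z_{i+1}).
$$
This proves the estimate for the derivative.

If $z_i\geq p_j$ we get $h(z_{i+1})=\log B_T+h(z_i)/\beta+O(1)$, which is within $3\eps_3s_j$ of $M_{r_j}^{-1}(h(z_i))$. For $i=0$ in case (a) we get $h(z_1)=\log\rho_T+O(1)$, which is within $3\eps_3s_j$ of $b_{r_j}=M_{r_j}^{-1}(H)$. Since $M_{r_j}^{-1}$ is the contraction by $1/\beta$ centered at $o_j$, Equation~\eqref{EquationDescent} holds for $i+1$.
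\end{proof}

Set $\ell_k:=(k+1)\log u$.

\begin{lemma}
\label{LemmaArrival}
Assume $(\mathrm H_r)$, and set $k:=k(r)$ and $k':=k(r-1)$. Then $\mathbf x$ is regular up to $T_r$, and
$$
\log B_{T_r}=a_r+\Delta b_{r-1}+\log p_{k'}+O(\ell_k),
\qquad
\log A_{T_r}\leq a_r+\Delta b_{r-1}+O(\ell_k).
$$
\end{lemma}

\begin{proof}
We have $y_r-Y_{k'}\geq\delta_k$, so Equation~\eqref{EquationPositionTwo} and accuracy give $|x_{T_r}|\leq p_{k'}/2$. Apply Lemma~\ref{LemmaDescent} successively for $j=k',k'-1,\dots,1$, starting in case (a) from $x_{T_r}$ and continuing in case (b). We obtain an orbit with symbols $W_1^{m+1}\cdots W_{k'}^{m+1}$ which ends at $x_{T_r}$. By Point (3) of Lemma~\ref{LemmaFixedPoint} it coincides with the corresponding part of $\mathbf x$.

Let $y:=x_{\tau_r+N_r}$ be its first point. If $k'\geq1$ then $h(y)\in V_1$, so $p\leq y\leq e^{-u/2}$. If $k'=0$ then $y=x_{T_r}$ and $|y|\leq p/2$. In both cases Lemma~\ref{LemmaRuns} applies to $x_{\tau_r}=g^{N_r}(y)$. Since $x_{\tau_r}=c_{\tau_r}$, the configuration is regular up to $T_r$.

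Put $X:=|B_{\tau_r}|\mu^{N_r}$. By Equation~\eqref{EquationPrepared} and the definition of $N_r$,
$$
\log X=a_r+\Delta b_{r-1}+O(\log u)
\quad\textrm{ and }\quad
A_{\tau_r}\leq Xu^{O(1)}.
$$
By Lemma~\ref{LemmaRuns}, the block $\sR^{N_r}$ contributes at most $Xu^{O(1)}$ to $A_{T_r}$, and $|B_{\tau_r+N_r}|=X(y+p)u^{O(1)}$. For $k'=0$ this finishes the proof.

For $k'\geq1$ we get $\rho_{\tau_r+N_r}=Xu^{O(1)}$. There remain $(m+1)k'$ blocks $W_j$. By Lemma~\ref{LemmaDescent}, each of them except the last multiplies $\rho$ by a factor $\asymp1$. The last one ends with $B_{T_r}\asymp p_{k'}\rho$, where $\rho$ is the value at its start. By Equation~\eqref{EquationBoundPeriod}, each block contributes to $A_{T_r}$ at most a constant times the value of $\rho$ at its start. Hence $B_{T_r}=Xp_{k'}e^{O(\ell_k)}$ and $A_{T_r}\leq Xe^{O(\ell_k)}$.
\end{proof}

\subsection{Departure from a return}

\begin{lemma}
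\label{LemmaDeparture}
Let $r$ be accurate, and if $r\geq1$ assume $(\mathrm H_r)$. Then $r+1$ is prepared.
\end{lemma}

\begin{proof}
Write $T:=T_r$ and $\rho:=\rho_T$. For $r\geq1$ let $\tau:=\tau_{r_{k(r)}}$ and $n:=n_r$. By Lemma~\ref{LemmaPosition}, $\mathbf x$ is regular up to $T+\tau$. Equations~\eqref{EquationBoundPeriod} and \eqref{EquationPositionOne} give
$$
|B_{T+\tau}|=\rho\,\mu^{-n}u^{O(1)}
\quad\textrm{ and }\quad
\rho_T+\dots+\rho_{T+\tau-1}=O(\rho).
$$
For $r=0$ the same holds with $\tau:=1$ and $n:=\nu_0$, because $p\,Df(-p)\asymp1$ and $\mu^{\nu_0}=u^{O(1)}$.

The block $\sR^n$ which follows ends at $y:=x_{\tau_{r+1}-1}$. By Point (2) of Lemma~\ref{LemmaFixedPoint} we have $y+p\asymp|y|\asymp p$ and $f(y)=x_{\tau_{r+1}}$. So $\mathbf x$ is regular up to $\tau_{r+1}$. By Lemma~\ref{LemmaRuns} this block contributes at most $\rho u^{O(1)}$ to $A_{\tau_{r+1}}$, and $\rho_{\tau_{r+1}-1}=\rho u^{O(1)}$. Since $|y|\,Df(y)\asymp1$, we get $|B_{\tau_{r+1}}|=\rho u^{O(1)}$. Finally $A_T\leq\rho$, by accuracy and because $b_r-a_r\geq2\eps_3s_{k(r)}$.

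All the implied constants here come from \S~\ref{SectionEstimates}. So Equation~\eqref{EquationPrepared} holds for $r+1$, with a constant $C_1$ independent of $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{TheoremRealization}}

We have $c_2=-p$, $B_2=\beta P^{\beta-1}$ and $A_2=1/P$. So $\Delta y_0=0$, $\Delta b_0=O(1)$, and the return $0$ is accurate. Lemma~\ref{LemmaDeparture} gives $(\mathrm H_1)$.

Assume $(\mathrm H_r)$ and let $k:=k(r)$. Lemmas~\ref{LemmaPosition} and \ref{LemmaArrival} then apply to $r$ and to all earlier returns $r'\geq1$, with constants independent of the return. By Equation~\eqref{EquationPositionTwo},
\begin{equation}
\label{EquationErrorDepth}
\Delta y_r=\alpha^{-1}\Delta b_{r_k-1}+O(\log u).
\end{equation}
In particular, returns of the same level have the same $\Delta y$ up to $O(\log u)$. Hence
$$
\log p_{k(r-1)}=-Y_{k(r-1)}-\Delta y_{r-1}+O(\log u).
$$
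By definition $\log B_{T_r}=b_r-y_r+\Delta b_r-\Delta y_r$. Comparing with Lemma~\ref{LemmaArrival} and using Equation~\eqref{EquationBandLength}, we obtain
$$
\Delta b_r-\Delta y_r=\Delta b_{r-1}-\Delta y_{r-1}+O(\ell_k).
$$
There are at most $(q+1)(k+1)$ returns of level at most $k$, so $\Delta b_r-\Delta y_r=O((k+1)\ell_k)$. Equation~\eqref{EquationErrorDepth} now gives
$$
|\Delta y_r|\leq\alpha^{-1}|\Delta y_{r_k-1}|+O((k+1)\ell_k).
$$
The return $r_k-1$ has level $k-1$ and $\alpha>1$, so iterating this inequality gives $\Delta y_r=O((k+1)\ell_k)$. Together with the bound on $A_{T_r}$ in Lemma~\ref{LemmaArrival}, this yields a constant $C_*\geq\max\{1,2C_1\}$, independent of $r$, such that
$$
|\Delta y_r|\leq e_k,
\qquad
|\Delta b_r|\leq e_k,
\qquad
\log A_{T_r}\leq a_r+e_k.
$$
For small $p$ we have $e_k\leq\eps_3s_k$ for all $k$ simultaneously. So $r$ is accurate, and Lemma~\ref{LemmaDeparture} gives $(\mathrm H_{r+1})$.

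By induction $\mathbf x$ is regular up to every $n$. It is therefore non-degenerate, and it is the critical orbit of $f$. The first three estimates of Theorem~\ref{TheoremRealization} have just been proved, and the fourth follows from Equation~\eqref{EquationPrepared}. \qed

\begin{thebibliography}{99}

\bibitem{Benedetto} R. Benedetto: \emph{Examples of wandering domains in $p$-adic polynomial dynamics}. C. R. Math. Acad. Sci. Paris 335 (2002), 615--620.

\bibitem{BL} A. Blokh, M. Lyubich: \emph{Measurable dynamics of $S$-unimodal maps of the interval}. Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 545--573.

\bibitem{Bruin} H. Bruin: \emph{Topological conditions for the existence of absorbing Cantor sets}. Trans. Amer. Math. Soc. 350 (1998), 2229--2263.

\bibitem{BKNS} H. Bruin, G. Keller, T. Nowicki, S. van Strien: \emph{Wild Cantor attractors exist}. Ann. of Math. 143 (1996), 97--130.

\bibitem{GSS} J. Graczyk, D. Sands, G. \'Swi\k{a}tek: \emph{Metric attractors for smooth unimodal maps}. Ann. of Math. 159 (2004), 725--740.

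\bibitem{KvS} O. Kozlovski, S. van Strien: \emph{Asymmetric unimodal maps with non-universal period-doubling scaling laws}. Comm. Math. Phys. 379 (2020), 103--143. arXiv:1907.05812.

\bibitem{Lyubich} M. Lyubich: \emph{Combinatorics, geometry and attractors of quasi-quadratic maps}. Ann. of Math. 140 (1994), 347--404.

\bibitem{MP} L. Marchese, L. Palmisano: \emph{Full families of generalized interval exchange transformations}. Nonlinearity 32 (2019), 110--142.

\bibitem{Martens} M. Martens: \emph{Distortion results and invariant Cantor sets of unimodal maps}. Ergodic Theory Dynam. Systems 14 (1994), 331--349.

\bibitem{dMvS} W. de Melo, S. van Strien: \emph{One-dimensional dynamics}. Springer, 1993.

\bibitem{Milnor} J. Milnor: \emph{On the concept of attractor}. Comm. Math. Phys. 99 (1985), 177--195.

\bibitem{OS} J. Olivares-Vinales, W. Shen: \emph{Non-existence of wandering intervals for asymmetric unimodal maps}. arXiv:2502.03666.

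\bibitem{Shen} W. Shen: \emph{Decay of geometry for unimodal maps: an elementary proof}. Ann. of Math. 163 (2006), 383--404.

\bibitem{Tsujii} M. Tsujii: \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems}. Invent. Math. 111 (1993), 113--137.

\end{thebibliography}

\end{document}
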